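\documentclass[11pt]{amsart}
\usepackage{amssymb,stmaryrd,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\ex}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HRW}{H^{\mathrm{RW}}}
\newcommand{\LAi}{\mathcal{L}^{\mathrm{Ai}}}
\newcommand{\ii}[1]{\llbracket #1\rrbracket}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}

\title{Airy universality for non-crossing random walks without log-concavity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $N$ random walk bridges of length $T$ on the integers, conditioned not to cross. The jump distribution is supported on an interval and has regular exponential tails. It need not be log-concave or exactly solvable. We prove that whenever $N\to\infty$ and $N=o(T)$, the top curves converge to the parabolic Airy line ensemble after one random affine function is subtracted from all of them. In particular, their gaps converge to those of the Airy point process. With random scale factors the same holds at positive density, for all $N\le\delta_0T$. No tightness is assumed. In place of monotone coupling we use a comparison principle proved by path surgery, and we iterate it from the macroscopic scale down to the scale of individual curves.
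\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Gibbsian line ensembles}

A \emph{line ensemble} is a sequence of random curves. It is \emph{Gibbsian} if any finite piece of it, given the rest, consists of independent bridges conditioned to stay in order. The central example is the \emph{parabolic Airy line ensemble}
\[
\LAi_i(t)=2^{-1/2}\big(\mathcal A_i(t)-t^2\big),
\]
where $\mathcal A$ is the Airy line ensemble of \cite{PS,CH}. Its bridges are Brownian, and $\mathcal A_1(0)$ has the GUE Tracy--Widom law. It is expected to describe the edge of $N$ non-crossing random walks whatever their jump distribution.

This is known for exactly solvable jumps \cite{DNV}. For general jumps there are two kinds of results. The first compares the whole system with Brownian motions, which requires the number of steps $T$ to be far larger than $N$. Baik and Suidan \cite{BS} take $T$ superexponential in $N$. Denisov, FitzGerald and Wachtel \cite{DFW} reach $N=T^a$ with $a<3/50$, for continuous-time walks conditioned to stay ordered forever.

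The second kind uses the Gibbs property. Extending \cite{Ber}, Serio \cite{Serio} showed, for log-concave jumps with a strong coupling, that one-point tightness of the top curve around a parabola implies tightness of the ensemble. Aggarwal and Huang \cite{AH} showed that a Brownian Gibbsian ensemble with a parabolic top curve is $\LAi$ plus a random affine function. Two obstacles separate these results from universality. The one-point estimate must be supplied, and it usually comes from exact formulas, as in the recent work of Liao \cite{Liao} and Liao and Zhang \cite{LZ} on the six-vertex model. Moreover, the arguments rest on monotone coupling, which fails without log-concavity.

In this paper we remove both obstacles. Our starting point is a question from the introduction of \cite{AH}: can the induction on scales used in \cite{Agg} for the bulk of lozenge tilings be carried out at the edge of a general model?

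\subsection{Main results}

Write $\ii{a,b}=[a,b]\cap\mathbb Z$. Let $\mu=\exp(-\HRW)$ be a probability distribution with support $\ii{\alpha,\beta}$, where $-\infty\le\alpha<\beta\le\infty$.

\begin{assumption}\label{a1}
There are $C_\mu,c_\mu>0$ such that $\mu(j+v)\le C_\mu e^{-c_\mu|v|}\mu(j)$ whenever $j\in\ii{\alpha,\beta}$, $v\in\mathbb Z$ and $jv\ge0$.
\end{assumption}

This holds for arbitrary positive weights on a finite interval, for every log-concave law, and for every bounded perturbation of a convex $\HRW$. It is in force throughout. Let $p_0$ and $\sigma^2$ be the mean and variance of $\mu$.

Let $T=T_N$, and let $L^N_1\ge\dots\ge L^N_N$ be independent $\mu$-walk bridges on $\ii{0,T}$, conditioned not to cross and linearly interpolated. Their ordered entry and exit data $(x_i)$ and $(y_i)$ may depend on $N$. Put
\[
\delta_N=\frac NT+\max_i\frac{|x_i|+|y_i-p_0T|}{\sqrt{NT}}.
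\]
The basic example is $x_i=0$, $y_i=\lfloor p_0T\rfloor$. Fix $\xi\in(0,1)$ and define
\begin{equation}\label{scaling}
f^N_i(t)=\frac{L^N_i(\xi T+\nu t)}{\sigma\sqrt\nu},\qquad \nu=2\xi(1-\xi)\,TN^{-1/3}.
\end{equation}

\begin{theorem}\label{main}
If $\delta_N\to0$ as $N\to\infty$, then there are random affine functions $\ell^N$ such that
\[
(f^N_i-\ell^N)_{i\ge1}\Longrightarrow\LAi
\]
uniformly on compact sets. One may take for $\ell^N$ the affine function that agrees at $t=0,1$ with $f^N_k(t)+2^{-1/2}t^2+2^{-7/6}(3\pi k)^{2/3}$, where $k=k_N\to\infty$ sufficiently slowly.
\end{theorem}

Thus the gap processes $f^N_i-f^N_{i+1}$ converge to those of $\LAi$ with no centering, and $\sqrt2\,(f_1^N(0)-f^N_{k}(0))-(3\pi k/2)^{2/3}$ has a Tracy--Widom limit. The second theorem allows $N$ to be proportional to $T$.

\begin{theorem}\label{dense}
There is $\delta_0=\delta_0(\mu,\xi)>0$ such that the following holds if $\delta_N\le\delta_0$ for all large $N$. There are random $\nu_N\in[\nu/2,2\nu]$ and $\sigma_N\in[\sigma/2,2\sigma]$ such that the conclusion of Theorem \ref{main} holds with $\nu_N,\sigma_N$ in place of $\nu,\sigma$ in the definition of $f^N$.
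\end{theorem}

For example, ratios of gaps at time $\xi T$ converge to their Airy counterparts, a statement that involves no normalization.

We do not prove that $\ell^N$, $\nu_N$ or $\sigma_N$ can be taken deterministic. In this respect our conclusion is weaker than those of \cite{BS,DFW}, which have deterministic centerings in their much smaller ranges of $N$.

We now describe the proof. Brownian curves at spacing $g$ exert a pressure $\pi^2/(3g^3)$ on one another; this is the Pokrovsky--Talapov law \cite{PT}. Suppose a smooth profile is more concave than its own pressure can sustain. We show that the walks cannot rise far above it, by cutting out the excursions that do and comparing partition functions. This costs a small error per \emph{cell} of height $g$ and duration $g^2$. The errors therefore do not restrict the ratio of $N$ to $T$, provided the spacing is large.

The comparison principle drives an improvement of flatness in the manner of Savin \cite{Savin}, run down to a random microscopic scale as in stochastic homogenization \cite{AS}. At the edge, the linearized limit shape equation is Laplace's equation in $\R^4$, and the edge is a removable line. Barriers for the same limit shape equation were used with monotone coupling in \cite{AH2}. The iteration produces limits that are defined only modulo affine functions. We lift them to genuine Gibbsian ensembles by a variance bound based on the Brascamp--Lieb inequality, and then apply \cite{AH}.

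\section{Line ensembles}

\subsection{The Brownian Gibbs property}

Line ensembles are random elements of $C(\mathbb N\times\R)$, with uniform convergence on compact sets. Ensembles defined on growing finite domains are extended arbitrarily. An ensemble has the \emph{Brownian Gibbs property} if it is strictly ordered and, given its values outside any $\ii{k_1,k_2}\times(a,b)$, the missing curves are standard Brownian bridges conditioned to keep the order.

\begin{proposition}[\cite{AH}]\label{AHthm}
Let $\mathcal L$ have the Brownian Gibbs property. Suppose that for each $\epsilon>0$ there is $M$ such that $\pr(|\mathcal L_1(t)+2^{-1/2}t^2|\le\epsilon t^2+M)\ge1-\epsilon$ for all $t$. Then $\mathcal L$ has the law of $\LAi$ plus an independent random affine function.
\end{proposition}

Let $[f]$ be obtained from $f$ by subtracting from every curve the affine function that agrees with $f_1$ at $0$ and $1$. We say that $f^N\Rightarrow f$ \emph{modulo affine functions} if $[f^N]\Rightarrow[f]$. We mostly work with the Brownian rescaling $\mathcal S_i(t)=2^{1/6}\LAi_i(2^{-1/3}t)$, whose parabola is $-t^2/2$.

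\subsection{$\HRW$-Gibbsian line ensembles}

A \emph{block} consists of $k$ independent $\mu$-walk bridges with given endpoints, conditioned on $L_0\ge L_1\ge\dots\ge L_{k+1}$. The \emph{ceiling} $L_0$ and \emph{floor} $L_{k+1}$ are given and may be infinite. An ordered discrete ensemble is \emph{$\HRW$-Gibbsian} if each rectangle of indices and times is a block given the rest. We call an index a \emph{row}. The \emph{reflection} $L_i\mapsto-L_{k+1-i}$ preserves blocks and Assumption \ref{a1}.

Let $\mu_p(j)\propto e^{\zeta(p)j}\mu(j)$ be the tilt with mean $p$, and let $\sigma_p^2$ be its variance. Fix a compact neighborhood $\mathsf I\subset(\lceil p_0\rceil-1,\lfloor p_0\rfloor+1)$ of $p_0$ on which $|\zeta|\le c_\mu/4$. Assumption \ref{a1} gives
\begin{equation}\label{tail}
\mu(j+v)\le Ce^{-c_\mu v}\mu(j)\qquad(j\in\ii{\lceil p_0\rceil-1,\beta},\ v\ge0),
\end{equation}
together with the mirror inequality. Both hold for $\mu_p$, $p\in\mathsf I$, with $c_\mu/2$. We start from slopes very close to $p_0$ and change them by a total of $O(1/s)$ with $s$ large, so all slopes below stay in $\mathsf I$.

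The \emph{cell coordinates} with parameters $t_0,a,p,s$ are
\[
X_i(t)=\frac{L_i(t_0+ts^2)-a-pts^2}{\sigma_ps},\qquad t\in s^{-2}\mathbb Z .
\]
A \emph{cell} is a closed unit time interval on one row, and $\int$ denotes $s^{-2}\sum_t$. Connectivity of points $(i,t)$ refers to nearest neighbors in this grid. Constants $C,c>0$ may change from line to line. They depend only on $\mu$ and on parameters declared fixed. We omit integer parts of large parameters where harmless.

\subsection{Main technical results}

\begin{definition}
Fix $A\ge1$. A \emph{fence of size $K$} for a block of $k\le K$ curves, on a time interval of length at most $AK$ in cell coordinates, is a family $\varphi_1,\dots,\varphi_k$ with
\[
|\varphi_i'|\le A,\qquad|\varphi_i''|\le A/K,\qquad\varphi_i-\varphi_{i+1}\ge1/A.
\]
A \emph{cap} is a union $U$ of components of $\{(i,t):X_i(t)>\varphi_i(t)\}$ that avoids the first and last times, and such that $X_{k+1}(t)\le\varphi_k(t)-1/A$ whenever $(k,t)\in U$. Its \emph{excess} is $u=(X-\varphi)\mathbf 1_U$.
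\end{definition}

\begin{definition}
A \emph{barrier} is a continuous function $\Phi(t,y)$ on $\mathsf T\times[0,1]$, where $\mathsf T$ is an interval of length at most $A$, with the following properties. For $0<y<1$ it is smooth, $\Phi_y<0$, and its first three $t$-derivatives are bounded by $A$. Its \emph{pressure} $P=\pi^2/(3|\Phi_y|^3)$ has $C^{1,1/2}$ norm at most $A$, and $P\ge\min(y,1-y)/A$. We put
\[
\mathcal D\Phi=-\Phi_{tt}-P_y .
\]
The associated fence is $\varphi_i(t)=K\Phi(t/K,y_i)$ for $1\le i\le K$, where from now on $y_i=(i-\frac12)/K$.
\end{definition}

The first technical result replaces monotone coupling. It is proved in Section \ref{S6}.

\begin{theorem}\label{comparison}
There is $C=C(A,\mu)$ such that the following holds for $\delta\le1/C$ and $K,s\ge\delta^{-C}$. Consider any barrier $\Phi$ and any block of $K$ curves on $K\mathsf T$. Call a cap \emph{strict} if $\mathcal D\Phi(t/K,y_i)\ge\delta$ at all of its points.
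\begin{enumerate}
\item[(a)] Outside an event of probability $\exp(-K^{3/2})$, every strict cap avoiding rows $1$ and $K$ has excess at most $C\delta K$.
\item[(b)] Outside an event of probability $\exp(-K^{1/3})$, the same holds if we allow row $K$ when $P(\cdot,1)\equiv0$, and allow row $1$ when $P(\cdot,0)\equiv0$ and $\Phi(\cdot,0)$ is concave.
\end{enumerate}
\end{theorem}

\begin{definition}\label{flat}
The \emph{edge profile} with parameters $\vartheta=(a,p,n)$ is
\[
\Pi^\vartheta_i(t)=a+pt-\tfrac12\sigma_p\sqrt n\,\big[(t/n)^2+(3\pi(i-\tfrac12))^{2/3}\big].
\]
Given a reference value $n_0$, put $s_K=\sqrt{n_0}\,K^{-1/3}$ and $W_K=\ii{1,K}\times[-Ks_K^2,Ks_K^2]$. An ensemble is \emph{$\epsilon$-flat on $W_K$} with parameters $\vartheta$ if $|L-\Pi^\vartheta|\le\epsilon Ks_K$ there.
\end{definition}

The second technical result says that a law of large numbers on any diverging scale forces Airy fluctuations. It is proved in Section \ref{S4}.

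\begin{theorem}\label{criterion}
There is $\epsilon_1>0$ with the following property. Let $K_N\to\infty$, let $\vartheta_N=(a_N,p_N,n_N)$ be deterministic, and take $n_0=n_N$. Suppose that $L^N$ is $\HRW$-Gibbsian in $W_{K_N}$, with no ceiling, and is $\epsilon_N$-flat there with parameters $\vartheta_N$ with probability tending to one. Suppose that $\epsilon_N$, $1/s_{K_N}$ and $|p_N-p_0|$ are at most $\epsilon_1$.
\begin{enumerate}
\item[(a)] If $\epsilon_N\to0$ and $s_{K_N}\to\infty$, then $L^N(n_N\,\cdot)/(\sigma_{p_N}\sqrt{n_N})\Rightarrow\mathcal S$ modulo affine functions.
\item[(b)] In general the same holds with $n_N,p_N$ replaced by random $n_N',p_N'$, where $n_N'/n_N$ and $\sigma_{p'_N}/\sigma$ lie in $[1/2,2]$.
\end{enumerate}
\end{theorem}

\subsection{Proof of Theorems \ref{main} and \ref{dense}}

\step1 We prove a law of large numbers. Use cell coordinates with $t_0=a=0$, $p=p_0$, $s=\sqrt{T/N}$, and take $K=N$. Define the semicircle quantile $\gamma$ and the radius $R_\eta$ by
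\[
\frac2\pi\int_{\gamma(y)}^1\sqrt{1-x^2}\,dx=y,\qquad R_\eta(t)=2\sqrt{\frac{(t+\eta)(1+\eta-t)}{1+2\eta}} .
\]
For small $\eta>0$, consider $\Phi=R_\eta(t)\gamma(y)+3\sqrt\eta+\eta t(1-t)$ on $[0,1]^2$. Then
\[
P=\frac{8(1-\gamma^2)^{3/2}}{3\pi R_\eta^3},\qquad P_y=\frac{4\gamma}{R_\eta^3},\qquad R_\eta''=-\frac4{R_\eta^3}.
\]
So $\Phi$ is a barrier with $A=A(\eta)$ and $\mathcal D\Phi=2\eta$. Its pressure vanishes at $y=0,1$, and $\Phi(\cdot,0)$ is concave. Also $\Phi\ge\sqrt\eta$ at $t=0,1$. Hence, if $\delta_N$ is small in terms of $\eta$, the whole set $\{X>\varphi\}$ is a cap. Theorem \ref{comparison}(b), applied to $X$ and to its reflection, gives
\begin{equation}\label{LLN}
\max_{i,t}|X_i(Nt)/N-R_0(t)\gamma(y_i)|\le C\sqrt\eta
\end{equation}
with probability tending to one, where $C$ does not depend on $\eta$.

\step2 We have $1-\gamma(y)=2^{-5/3}(3\pi y)^{2/3}+O(y^{4/3})$. Move the time origin to $\xi T$ and expand $R_0$ to second order. The resulting profile is, up to the ratio $\sigma_{p_N}/\sigma=1+O(\sqrt{\delta_N})$, the edge profile with
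\[
p_N=p_0+\sigma R_0'(\xi)\sqrt{N/T},\qquad n_N=2^{-1/3}\nu.
\]
Take $K_N=\sqrt\eta\,N$. Then \eqref{LLN} implies $C(\eta^{1/6}+\sqrt{\delta_N})$-flatness on $W_{K_N}$, and $s_{K_N}\ge c\sqrt{T/N}$.

If $\delta_N\to0$, we let $\eta\to0$ slowly and use Theorem \ref{criterion}(a). Otherwise we fix $\eta$ small, then $\delta_0$ small, and use Theorem \ref{criterion}(b). In both cases $f^N\Rightarrow\LAi$ modulo affine functions.

For fixed $k$, the ensemble $f^N-\ell^N$ is a continuous function of $[f^N]$. Moreover, $\mathcal A_k(t)+(3\pi k/2)^{2/3}\to0$ in probability as $k\to\infty$, by \cite{Sos}. A diagonal argument finishes the proof. \qed

\section{Properties of random walks}\label{S3}

\subsection{A single walk}

This subsection uses lattice units. Let $\varphi$ be a real sequence with increments in $\mathsf I$. Under $\pr^\varphi$, the walk $L$ has independent steps with laws $\mu_{\varphi(t+1)-\varphi(t)}$, so $u=L-\varphi$ is a martingale. A subscript $x$ means $u(0)=x$. The invariance principle and the local limit theorem \cite{DM} hold uniformly in $\varphi$. By \eqref{tail}, the overshoot over a level, given that a step crosses it, has a uniform exponential tail. All of this also holds for the reversed walk.

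For a time interval of $n$ steps put $\osc=\max u-\min u$ and
\[
\Gamma=c_1\min(\osc^2/n,\ \osc).
\]

\begin{lemma}\label{walk}
If $c_1$ is small, the following hold for all $n\ge1$.
\begin{enumerate}
\item[(i)] $\ex_x e^{2\Gamma}\le C$ and $\ex_x[e^\Gamma;u(n)=x']\le Cn^{-1/2}$.
\item[(ii)] For $x,x'>0$,
\[
\ex_x[e^\Gamma;u>0]\le C(1+x)n^{-1/2},\qquad\ex_x[e^\Gamma;u>0,u(n)=x']\le C(1+x')n^{-1}.
\]
\end{enumerate}
There is also $C_0$ such that the following hold for fixed small $\omega>0$, $h=\omega\sqrt n$ and $n\ge n_*(\omega)$.
\begin{enumerate}
\item[(iii)] From $x\in(-1,0]$, with probability at least $cn^{-1/2}$, $u$ stays in $[-3h,0]$ for $n$ steps, is at most $-1$ from step $C_0$ on, and ends in $[-2h,-h]$.
\item[(iv)] Over any duration in $[n,3n]$, $u$ travels between two prescribed lattice positions in $[-2h,-h]$, staying in $[-3h,-h/2]$, with probability at least $cn^{-1/2}$.
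\end{enumerate}
\end{lemma}

\begin{proof}
We decrease $c_1$ finitely many times. Doob's inequality gives $\pr(\osc\ge z)\le Ce^{-c\min(z^2/n,z)}$, which proves the first bound in (i). For the second, cut the interval in two. Then $\Gamma$ is at most a constant times the larger of the corresponding quantities for the halves. Apply the first bound to that half, reversed if it is the second half, and the local bound $Cn^{-1/2}$ to the other.

For (ii) we may assume $x<\sqrt n$. Let $\tau$ be the exit time of $(0,\sqrt n)$. Optional stopping and the overshoot bound show that the exit is at the top with probability at most $C(1+x)n^{-1/2}$. Hence $\ex\tau\le C\ex u(\tau)^2\le C(1+x)\sqrt n$, and so $\pr(\tau>n)\le C(1+x)n^{-1/2}$. On $\{\tau>n\}$ we have $\Gamma\le c_1$. After an exit at the top we use the overshoot bound and (i). This proves the first bound. The second follows by using the first, reversed, on the second half of the interval, and (i) on the first half.

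For (iii), let the first $C_0$ steps equal $\lceil p_0\rceil-1$, which brings $u$ below $-2$. By optional stopping, $u$ then exits $[-3h/2,-1]$ at the bottom with probability at least $c/h$. As above, this exit takes more than $n/2$ steps with probability at most $Ch/n=C\omega^2/h$. These two constants do not depend on $\omega$. After the exit, $u$ stays in $[-2h,-h]$ with probability at least $c(\omega)$.

For (iv), use the invariance principle to keep $u$ in $[-5h/2,-3h/4]$ and to bring it within $\sqrt{\epsilon n}$ of the target when $\epsilon n$ steps remain. The target is then hit with probability at least $c(\epsilon n)^{-1/2}$. By (i), it is hit with oscillation above $h/4$ with probability at most $C(\epsilon n)^{-1/2}e^{-c\omega^2/\epsilon}$. Take $\epsilon$ small.
\end{proof}

\subsection{The free energy of a box}

We return to cell coordinates and keep the notation $\pr^\varphi$.

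\begin{lemma}\label{box}
Let $m$ be large, $\tau=m^{1/4}$, $s\ge m^{100}$, $g\in[1/A,m]$ and $P=\pi^2/(3g^3)$. Suppose $|\varphi_j'|\le A$ and $|\varphi_j(t)-(b+qt-jg)|\le m^{-3}$ for $0\le j\le m$ and $0\le t\le\tau$. Let $X_1,\dots,X_{m-1}$ be independent with laws $\pr^{\varphi_j}$.
\begin{enumerate}
\item[(a)] For all starting points,
\[
\ex\Big[e^{-P\int_0^\tau(X_1-X_{m-1})};\,X_1\ge\dots\ge X_{m-1}\Big]\le\exp\Big(-\frac{\pi^2m\tau}{2g^2}+Cm^{21/20}\Big).
\]
\item[(b)] Let $0<d<g/4$, and call $\{|X_j-\varphi_j+d|\le m^{-2}\}$ the \emph{gate} of $X_j$. If the curves start in their gates, then with probability at least $\exp(-\pi^2m\tau/(6g^2)-Cm^{21/20})$ they end in their gates and satisfy $\varphi_0-g/4\ge X_1\ge\dots\ge X_{m-1}\ge\varphi_m$ throughout.
\end{enumerate}
\end{lemma}

\begin{proof}
We use Sakhanenko's theorem \cite{Sak}. Independent centered variables with $\lambda\ex|\xi_j|^3e^{\lambda|\xi_j|}\le\ex\xi_j^2$ can be coupled to independent Gaussians of the same variances so that the maximal difference $\Delta$ of the partial sums satisfies $\ex e^{c\lambda\Delta}\le1+\lambda(\sum\ex\xi_j^2)^{1/2}$. Our variances are $\sigma_p^2(1+O(1/s))$. So, outside an event of probability $e^{-m^2}$, the processes $X_j(t)-X_j(0)-qt$ are within $3m^{-3}$ of independent standard Brownian motions $B_j$. This event is negligible in both parts.

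Put $n=m-1$. Let $q_t$ be the kernel of $n$ Brownian motions killed on colliding or on leaving an interval of length $D$. By \cite{KM}, its eigenfunctions are determinants of sines, and its lowest eigenvalue is $E(D)=\sum_{j\le n}\pi^2j^2/(2D^2)\ge\pi^2n^3/(6D^2)$. Since $\|q_1(x,\cdot)\|_2^2=q_2(x,x)\le1$, the probability of surviving to time $\tau$ is at most $D^{n/2}e^{-(\tau-1)E(D)}$.

(a) We may discard the event that $|B_1|$ or $|B_n|$ reaches $m^{4/5}$, whose probability is at most $Ce^{-cm^{27/20}}$. If the $X_j$ are ordered, the motions $X_j(0)+B_j-j/m$ then survive in an interval of length $D=X_1(0)-X_n(0)+2m^{4/5}+2$. Also $X_1-X_n\ge D-5m^{4/5}$. The expectation is therefore at most
\[
e^{C\tau m^{4/5}}\cdot D^{n/2}e^{-PD}\cdot\exp\Big(-(\tau-1)\Big[PD+\frac{\pi^2n^3}{6D^2}\Big]\Big).
\]
The middle factor is at most $e^{Cm\log m}$. The bracket is minimal at $D=ng$, where it equals $\pi^2n/(2g^2)$.

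(b) Split $B_j$ into its endpoint and an independent bridge $\tilde B_j$. With probability at least $e^{-Cm\log m}$, every endpoint brings its curve within $m^{-2}/2$ of the center of its gate. Put $g'=g-10m^{-2}$. It then suffices that the curves $-jg'+\tilde B_j$ stay ordered inside $[-(n+\frac12)g',-\frac12g']$. This has probability $(2\pi\tau)^{n/2}q_\tau(z,z)$, where $z_j=-jg'$ and $D=ng'$.

The vectors $(\sin(\pi l(j-\frac12)/n))_{j\le n}$, $l\le n$, are orthogonal, with squared norms at least $n/2$. So the square of the normalized ground state at $z$ is at least $(g')^{-n}$. All terms in the spectral expansion of $q_\tau(z,z)$ are nonnegative. Hence $q_\tau(z,z)\ge(g')^{-n}e^{-\tau E(ng')}$, which proves (b).
\end{proof}

\section{Proof of Theorem \ref{criterion}}\label{S4}

\subsection{Two important bounds}

We also need flatness away from the edge. The \emph{bulk profile} with parameters $\vartheta=(a,p,n)$ is $\Pi^\vartheta_i(t)=a+pt-\sigma_p\sqrt{\pi n}\,i$. In the bulk we put $s_K=\sqrt{n_0}$ and
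\[
W_K=\ii{i_0-K,i_0+K}\times[t_0-Ks_K^2,t_0+Ks_K^2],
\]
and define flatness as in Definition \ref{flat}. The \emph{boundary} of a window consists of its first and last times, its last row and, in the bulk, its first row.

Suppose two profiles with $n,n'\in[n_0/2,2n_0]$ differ by at most $2\epsilon Ks_K$ on the boundary. Evaluate them at three times on the last row, or at the corners in the bulk. This shows that they differ by at most $C\epsilon Ks_K$ on $W_K$ and that
\begin{equation}\label{close}
|n'/n-1|+s_K|p'-p|\le C\epsilon .
\end{equation}
Thus, at the price of a constant factor in $\epsilon$, the parameters of a flat ensemble may be chosen as a function of its boundary values. We call this \emph{refitting}.

The next two propositions are proved in Sections \ref{S5} and \ref{S62}.

\begin{proposition}\label{improve}
There are $\epsilon_0,C>0$ and $\theta\in(0,1)$, with $1/\theta\in\mathbb N$, such that the following holds for $\HRW$-Gibbsian ensembles when $\epsilon\le\epsilon_0$ and $K,s_K\ge\epsilon^{-C}$. Exclude an event of probability $\exp(-K^{1/4})$ at the edge, or $\exp(-K^{7/5})$ in the bulk. If $L$ is $\epsilon$-flat on $W_K$ with some $\vartheta$ such that $n\in[n_0/2,2n_0]$, then it is $\epsilon/2$-flat on $W_{\theta K}$ with some $\vartheta'$ satisfying \eqref{close}.
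\end{proposition}

\begin{proposition}\label{dominate}
Fix $k,R,B$. For large $s$, consider a block of $k$ curves on $[-R-5,R+5]$ in cell coordinates, with any floor and no ceiling. If $E$ depends only on the curves on $[-R,R]$, then
\[
\pr\big(E,\ \max|X|\le B\big)\le C\sup_x\mathbf P_x(E)^{1/2}.
\]
Here $\mathbf P_x$ is the law of $k$ independent $\mu_p$-walks started from $x$ at time $-R-1$.
\end{proposition}

We iterate Proposition \ref{improve}, starting from $\epsilon$-flatness on $W_K$ with $n=n_0$. At each size $K'=\theta^jK$ we first raise the flatness parameter to $\min(K',s_{K'})^{-1/C}$ if it is smaller than this. At the edge, $s_{K'}$ grows geometrically as $K'$ decreases. Summing geometric series, we obtain the following for small $\epsilon$, large $s_K$ and $K'\ge C$. Outside an event of probability $C\exp(-K'^{1/4})$, the ensemble is $\epsilon'$-flat on $W_{K'}$ with parameters $\vartheta'$, where
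\begin{equation}\label{iterate}
\epsilon'\le C\big(K'^{-c}+(K'/K)^c\big),\qquad|n'/n-1|+s_K|p'-p|\le C\big(\epsilon+s_K^{-c}+K'^{-c}\big).
\end{equation}
The second bound keeps $n'$ in $[n_0/2,2n_0]$ along the way. In the bulk the same holds when $s_K\ge K$, with exceptional probability $C\exp(-K'^{7/5})$.

\subsection{Tightness and the Gibbs property}

Until Section \ref{S44} we assume the hypotheses of part (a). Put $Y^N=L^N(n_N\,\cdot)/(\sigma_{p_N}\sqrt{n_N})$. After shrinking $K_N$ by a bounded factor, we may assume it is a power of $1/\theta$. For each large power $K$ of $1/\theta$, \eqref{iterate} shows that with probability at least $1-C\exp(-K^{1/4})-o(1)$ there is an affine $\ell_K$ with
\begin{equation}\label{locallaw}
\big|Y_i^N(t)-\ell_K(t)+\tfrac12t^2+\tfrac12(3\pi i)^{2/3}\big|\le CK^{2/3-c}\qquad(i\le K,\ |t|\le K^{1/3}).
\end{equation}
We may take $c<1/3$. In lattice units, the slope of $\ell_K$ is $p_N+o(1)$.

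\begin{lemma}\label{tight}
The sequence $[Y^N]$ is tight, and every subsequential limit $Y$ is strictly ordered. Let $Y^{(k)}$ be $Y$ minus the affine function that agrees with $Y_{k+1}$ at $0$ and $1$. Then the top $k$ curves of $Y^{(k)}$ have the Brownian Gibbs property.
\end{lemma}

\begin{proof}
Fix $k,R$ and take $K$ much larger. Refit on $W_K$ to obtain $(a',p')$, and use cell coordinates with these values and $s=\sqrt{n_N}$. On the flatness event, the curves are bounded in $W_K$ by a constant $B(K)$. Condition on the exterior of $\ii{1,k}\times(-R-5,R+5)$, which determines $(a',p')$, and apply Proposition \ref{dominate}.

Under $\mathbf P_x$, the modulus of continuity is controlled uniformly in $x$. Also, the local limit theorem on $[-R-1,-R]$ gives
\[
\mathbf P_x\Big(\min_{[-R,R]}(X_i-X_{i+1})\in[0,\eta]\Big)\le C(\eta+1/s).
\]
The flatness event has probability close to one when $K$ is large. Tightness and strict ordering follow.

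The function subtracted in $Y^{(k)}$ is unchanged by resampling the top $k$ curves. Before the limit, its lattice slope is $p_N+o(1)$ in probability. So the free bridges in the discrete Gibbs property converge to standard Brownian bridges, by the invariance principle and the local limit theorem. The limiting boundary data are strictly ordered. Hence the Brownian non-crossing event has positive probability, and its boundary is null \cite[Corollaries 2.9 and 2.10]{CH}. The conditioned laws therefore converge, and the Gibbs property passes to the limit as in \cite[Section 4.3]{Serio}.
\end{proof}

Fix such a limit $Y$. It inherits \eqref{locallaw}. Put $\kappa_i=(\log i)^{3/4}$.

\begin{lemma}\label{bulk}
Let $i$ be large and $|t_0|\le i^{1/3}$. With probability at least $1-i^{-10}$, there is an affine $\ell$ such that $|Y_j(t)-\ell(t)|\le C\kappa_ii^{-1/3}$ for $|j-i|\le1$ and $|t-t_0|\le\kappa_ii^{-2/3}$.
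\end{lemma}

\begin{proof}
Use \eqref{locallaw} with $K\in[8i,8i/\theta]$, and put $\epsilon=K^{-c}$. By Taylor expansion, $L^N$ is $C\sqrt\epsilon$-flat on the bulk window of size $\sqrt\epsilon K$ centered at $(i,n_Nt_0)$, with reference value $n_0=\pi n_N(3\pi i)^{-2/3}$. Iterate down to a size that is a large constant multiple of $\kappa_i$. The total exceptional probability is at most $C\exp(-i^{1/4})+C\exp(-(\log i)^{21/20})+o(1)$. Now let $N\to\infty$.
\end{proof}

\subsection{A variance bound}

The normalization of $Y^{(k)}$ depends on $k$, so Proposition \ref{AHthm} does not yet apply. To find a single normalization we bound the fluctuations of the top curve.

\begin{lemma}\label{logconcave}
Let $e^{-V}$ be a probability density, where $V:\R^d\to(-\infty,\infty]$ is strongly convex, and let $f\ne0$ be linear. Suppose that on an open set $G$ of probability at least $1/3$, $V$ is $C^2$ and $f(v)^2\le B\langle v,\nabla^2V\,v\rangle$ for all $v$. Then $\Var f\le CB$.
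\end{lemma}

\begin{proof}
Approximate $V$ by mollified Moreau envelopes. The densities converge in $L^1$, and the Hessians converge locally uniformly on $G$. By Fatou's lemma we may therefore assume that $V$ is smooth with bounded Hessian, replacing $B$ by $2B$ and $1/3$ by $1/4$.

Take $f$ as the first coordinate, and let $e^{-F}$ be its density, with maximum $M$. Then $F''=\ex[V_{11}\mid f]-\Var(V_1\mid f)$. The Brascamp--Lieb inequality \cite{BL} states that $\Var h\le\ex\langle\nabla h,(\nabla^2V)^{-1}\nabla h\rangle$. Applied on the level sets of $f$, it bounds $F''$ below by the conditional mean of the Schur complement $\min_{f(v)=1}\langle v,\nabla^2V\,v\rangle$. Thus $F''\ge\pr(G\mid f)/B$. Since $F'$ is monotone and $\ex|F'|=2M$,
\[
\frac{\pr(G)}B\le\frac{\pr(|F'|>B^{-1/2})}B+\ex\big[F'';|F'|\le B^{-1/2}\big]\le\frac{4M}{\sqrt B}.
\]
A log-concave density on $\R$ with maximum $M$ has variance at most $C/M^2$.
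\end{proof}

\begin{lemma}\label{variance}
Let $\Lambda_k=\ii{1,k}\times(-k^{1/3},k^{1/3})$, where $k=2^j-1$ and $j\ge2$. The conditional variances of $Y_1^{(k)}(0)$ and $Y_1^{(k)}(1)$, given the exterior of $\Lambda_k$, are tight as $k\to\infty$.
\end{lemma}

\begin{proof}
The idea is that integrating out a few variables turns the ordering constraint into a quadratic coupling between neighboring curves.

\step1 For even $i$, divide $[-i^{1/3},i^{1/3}]$ into equal intervals $J$ with $\frac12\kappa_ii^{-2/3}\le|J|\le\kappa_ii^{-2/3}$. Call $(i,J)$ a \emph{tile}. At the midpoint of $J$, consider the distances from $Y_i$ to $Y_{i\pm1}$ and to the chord of $Y_i$ over $J$. Let $G_M$ be the event that these are at most $(M+C\sqrt{\kappa_i})\sqrt{|J|}$ for all tiles with $i<k$.

Row $i$ has at most $Ci$ tiles. By Lemma \ref{bulk}, $\pr(G_M)\to1$ as $M\to\infty$, uniformly in $k$. It therefore suffices to bound the variances by a constant $C_M$ for every exterior under which $G_M$ has probability at least $1/2$.

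Fix such an exterior. Impose the ordering only on a finite time grid containing $0$, $1$ and all endpoints and midpoints of tiles. As the grid is refined, these laws converge in total variation to the true one. So it suffices to treat a fine grid, with $\pr(G_M)\ge1/3$. Interpolate linearly between grid times. The density is then proportional to $\exp(-\frac12\sum_i\int x_i'^2)$ on a convex polyhedron.

\step2 For each tile let $b$ be the symmetric tent function on $J$ of height $\sqrt{|J|}/2$, so that $\int b'^2=1$. Write $x_i=z_i+\lambda b$ on $J$, where $z_i$ meets its chord at the midpoint. Put $z=x$ outside the tiles. Adjacent rows have different parities, so each constraint involves at most one $\lambda$. Given $z$, the $\lambda$'s are therefore independent standard Gaussians restricted to intervals $[\lambda^-,\lambda^+]$, where
\[
\lambda^-=\max\frac{z_{i+1}-z_i}b,\qquad\lambda^+=\min\frac{z_{i-1}-z_i}b ,
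\]
and the extrema are over interior grid times of $J$. Up to normalization, $z$ has density $e^{-V}$ on a convex set, with
\[
V(z)=\frac12\sum_i\int z_i'^2+\sum_{\text{tiles}}\psi(\lambda^-,\lambda^+),\qquad\psi=-\log Z,\quad Z=\int_{\lambda^-}^{\lambda^+}e^{-\lambda^2/2}\,d\lambda .
\]
The function $\psi$ is convex by Pr\'ekopa's theorem. It increases in $\lambda^-$, which is convex in $z$, and decreases in $\lambda^+$, which is concave. So $V$ is strongly convex. With $e_\pm=e^{-(\lambda^\pm)^2/2}$, direct differentiation gives
\[
\det\nabla^2\psi=\frac{e_-e_+}{Z^3}\Big(Z+\int_{\lambda^-}^{\lambda^+}(\lambda-\lambda^-)(\lambda^+-\lambda)e^{-\lambda^2/2}\,d\lambda\Big)\ge\frac{e_-e_+}{Z^2},
\]
while the trace is at most $C(1+|\lambda^-|+|\lambda^+|)/Z^2$. On $G_M$ we have $|\lambda^\pm|\le4(M+C\sqrt{\kappa_i})$. Since $\kappa_i=o(\log i)$, the least eigenvalue of $\nabla^2\psi$ is then at least $c_Mi^{-1/10}$.

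\step3 Near almost every $z$, the functions $\lambda^\pm$ are linear and are attained at fixed times $t^\pm$. So on an open set of probability at least $1/3$, the form $Q(v)=\langle v,\nabla^2V\,v\rangle$ satisfies
\[
Q(v)\ge\sum_i\int v_i'^2+c_M\sum_{\text{tiles}}\frac{i^{-1/10}}{|J|}\Big[(v_{i-1}-v_i)(t^+)^2+(v_{i+1}-v_i)(t^-)^2\Big].
\]
For any $t\in J$ we have $\int_Jh^2\le2|J|h(t)^2+2|J|^2\int_Jh'^2$. Hence, for powers of two $q$ with $4q\le k+1$, and with $I_q=[-q^{1/3},q^{1/3}]$,
\[
\sum_{i=q}^{4q-2}\int_{I_q}(v_i-v_{i+1})^2\le C_Mq^{-4/3+1/5}Q(v).
\]
Let $\bar v_q$ be the average of $v$ over $\ii{q,2q-1}\times I_q$. To compare $\bar v_q$ with $\bar v_{2q}$, change first the rows and then the time interval. Cauchy--Schwarz gives
\[
|\bar v_q-\bar v_{2q}|^2\le C_M\big(q^{2/3}q^{-4/3+1/5}+q^{-2/3}\big)Q(v)\le C_Mq^{-7/15}Q(v).
\]
For the last value $q=(k+1)/2$ we have $\bar v_q^2\le Ck^{-2/3}Q(v)$, since $v$ vanishes at times $\pm k^{1/3}$. Also $|v_1(t)-\bar v_1|^2\le2Q(v)$ for $t=0,1$. Summing over $q$ gives $v_1(t)^2\le C_MQ(v)$. Since $z_1=x_1$, Lemma \ref{logconcave} finishes the proof.
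\end{proof}

\subsection{Completion of the proof}\label{S44}

(a) Subtract from $Y^{(k)}$ the affine function that agrees at $t=0,1$ with the conditional mean of $Y^{(k)}_1(t)$ given the exterior of $\Lambda_k$. The resulting ensemble $\tilde Y^k$ is Gibbsian in $\Lambda_k$, and $[\tilde Y^k]=Y$. By Lemma \ref{variance}, these ensembles are tight. A subsequential limit $\tilde Y$ is strictly ordered, because $[\tilde Y]$ has the law of $Y$. As in Lemma \ref{tight}, it has the Brownian Gibbs property.

By \eqref{locallaw} and Borel--Cantelli, the functions $\ell_K$ exist almost surely for all large $K$. They satisfy $|\ell_K(t)-\ell_{\theta K}(t)|\le CK^{2/3-c}+CK^{1/3-c}|t|$. Summing over scales shows that $\tilde Y_1(t)=-t^2/2+o(t^2)$ almost surely. After Brownian rescaling, Proposition \ref{AHthm} shows that $Y$ has the law of $[\mathcal S]$. This proves (a). The proof applies to all $p_N$ in a fixed neighborhood of $p_0$ that does not depend on $\epsilon_1$.

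(b) Take $\epsilon_1$ small, and use \eqref{iterate} with $K'$ of order $\sqrt{K_N}$. Then $\epsilon'\to0$ and $s_{K'}\to\infty$. Refit on $W_{K'}$ to obtain $(a'_N,p'_N,n'_N)$, and condition on the boundary and exterior of this window. For a set of exteriors of probability tending to one, the conditional laws satisfy the hypotheses of (a) with these parameters and window size $K'/8$. Part (a) applies along every sequence of such exteriors, and (b) follows. \qed

\section{Improvement of flatness}\label{S5}

In this section we deduce Proposition \ref{improve} from Theorem \ref{comparison}.

\subsection{Harmonic approximation}

Consider a block of $K$ curves on $[-K,K]$ in cell coordinates. At the edge there is no ceiling, and we put
\[
r=(3\pi y)^{1/3},\qquad\Pi=-\tfrac12(t^2+r^2),\qquad\Omega=(-1,1)\times\{x\in\R^3:|x|<(3\pi)^{1/3}\}.
\]
We regard functions of $(t,r)$ as radial functions on $\Omega$, with $r=|x|$. In the bulk we put $r=y$, $\Pi=-\sqrt\pi\,y$ and $\Omega=(-1,1)\times(0,1)$. In both cases define a function on the grid points of $\Omega$ by
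\[
v(t,y_i)=\epsilon^{-1}\big(X_i(Kt)/K-\Pi(t,y_i)\big).
\]

\begin{lemma}\label{harmonic}
Let $\eta_0>0$, let $\epsilon$ be small in terms of $\eta_0$, and let $K,s\ge\epsilon^{-C}$. Exclude an event of probability $K\exp(-K^{1/3})$ at the edge, or $K\exp(-K^{3/2})$ in the bulk. If $|v|\le1$, then there is a harmonic function $h$ on $\Omega$, radial at the edge, such that $|h|\le1$ and $|v-h|\le\eta_0$ within distance $1/4$ of the center of $\Omega$.
\end{lemma}

\begin{proof}
We split the proof into four steps.

\step1 Let $\psi$ be a polynomial with rational coefficients, in $(t,r^2)$ at the edge and in $(t,r)$ in the bulk. For $\epsilon$ small in terms of $\psi$, the function $\Phi=\Pi+\epsilon\psi$ is a barrier with an absolute constant $A$. At the edge, $\Phi(\cdot,0)$ is concave and
\[
P=y(1-\epsilon\psi_r/r)^{-3},\qquad P_y=1+\epsilon(\psi_{rr}+2\psi_r/r)+O(\epsilon^2).
\]
In the bulk, $P_y=\epsilon\psi_{yy}+O(\epsilon^2)$. So in both cases
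\[
\mathcal D\Phi=-\epsilon\Delta\psi+O_\psi(\epsilon^2),
\]
where $\Delta$ is the Laplacian of $\Omega$.

Enumerate the polynomials. Apply Theorem \ref{comparison} with $\delta=\epsilon^2$ to the first $j(\epsilon)$ of them and to their reflections, where $j(\epsilon)\to\infty$ slowly. We exclude the union of the exceptional events.

Now take any sequence of remaining configurations $v_n$ with $\epsilon_n\to0$ and $|v_n|\le1$. For each $\psi$ and each $\eta>0$, the following holds for large $n$.
\begin{itemize}
\item[($*$)] If a component of $\{v_n>\psi\}$ avoids the boundary of the window and $\Delta\psi\le-\eta$ on it, then $v_n\le\psi+C\epsilon_n$ on it. The mirror statement holds for $\{v_n<\psi\}$.
\end{itemize}
It suffices to show that a subsequence converges locally uniformly to a harmonic function. Pass to a subsequence along which the graphs converge in the Hausdorff metric. Let $v^*$ and $v_*$ be the upper and lower envelopes of the limit. They are upper and lower semicontinuous, respectively.

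\step2 We show that $v^*$ is subharmonic. Suppose $v^*-\psi$ has a strict local maximum $0$ at $z$, with $\psi$ smooth and $\Delta\psi(z)<0$. At the edge we may assume that $\psi$ is radial. Indeed, if $z$ is on the axis $r=0$, we average over rotations. Otherwise we extend $\psi$ radially from the half-plane through $z$. This does not increase $\Delta\psi(z)$, because the restriction of $\psi$ to the sphere through $z$ has a local minimum there.

Lower $\psi$ slightly and approximate it in $C^2$ by one of our polynomials. For large $n$, some component of $\{v_n>\psi\}$ lies in a small neighborhood of $z$, and $\max(v_n-\psi)$ on it is bounded away from zero. This contradicts ($*$). So $v^*$ is a viscosity subsolution, and hence subharmonic. Likewise $v_*$ is superharmonic.

\step3 We show that $v^*=v_*$ where $r>0$, by a planar argument in the spirit of \cite{Serrin}. Suppose $d=v^*(z)-v_*(z)>0$, and fix $\eta\ll d$. Choose $\rho$ small, so that for large $n$ we have $v_n\ge v_*(z)-\eta$ on the square of radius $10\rho$ about $z$ in the $(t,r)$ plane. Let $(\tilde t,\tilde r)$ be coordinates centered at $z$ in units of $\rho$.

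Apply ($*$) to a polynomial close to $v^*(z)-\eta-\eta t^2$. It follows that a grid path on which $v_n\ge v^*(z)-3\eta$ joins a point tending to $z$ to the boundary of the window. Along a subsequence, this path first leaves $[-1,1]^2$ through a fixed side. We treat the side $\tilde t=1$; the others are the same after reflecting or exchanging $\tilde t$ and $\tilde r$. The path then crosses the rectangle $[\frac12,1]\times[-2,3]$ from left to right within $|\tilde r|\le1$. On this rectangle put
\[
\psi=v_*(z)-\eta+\tfrac d2(\chi-2e^{-50}),\qquad\chi=e^{-10(\tilde r+2)}\sin\big(2\pi(\tilde t-\tfrac12)\big).
\]
Where $v_n<\psi$ we have $\chi>2e^{-50}$. So this set avoids the left, right and top sides. On it, $\Delta\psi$ is bounded below by a positive constant if $\rho$ is small, since $100>4\pi^2$. The set also avoids the crossing path. These facts survive polynomial approximation of $\psi$.

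The components above the crossing are therefore enclosed in the rectangle, and ($*$) applies to them. We conclude that $v_*\ge v_*(z)-\eta+cd$ on the disc of radius $1/10$ about $(3/4,2)$. This disc lifts to a fixed fraction of the ball of radius $4\rho$ about $z$ in $\Omega$. Superharmonicity gives $v_*(z)\ge v_*(z)-\eta+c'd$ with an absolute constant $c'$. This is false for small $\eta$.

\step4 Thus $v^*=v_*$ is a bounded harmonic function $h$ on $\{r>0\}$. In the bulk we are done. At the edge, $h$ extends harmonically across the axis, which is a line in $\R^4$. A subharmonic or superharmonic function that equals $h$ almost everywhere equals it everywhere. So $v^*=v_*=h$ on $\Omega$, and the convergence is locally uniform.
\end{proof}

\subsection{Proof of Proposition \ref{improve}}

Condition on the boundary and exterior of $W_K$ and refit, so that $\vartheta$ is deterministic. Put $K'=K/8$. Use the cell coordinates given by $\vartheta$, with $s=\sqrt n\,K'^{-1/3}$ at the edge and $s=\sqrt n$ in the bulk. Take the top $K'$ rows at the edge and the central $K'$ rows in the bulk. These rows, on $[-K',K']$, lie inside $W_K$, and $\Pi^\vartheta$ becomes $\Pi$. Apply Lemma \ref{harmonic} with $\bar\epsilon=C\epsilon$.

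At the edge, a radial harmonic function bounded by one has the expansion
\[
h=h_0+h_1t+h_2(t^2-r^2/3)+O(|t|^3+r^3),
\]
with bounded coefficients. With $\kappa=1-2\bar\epsilon h_2$ we have
\[
\Pi+\bar\epsilon h_2(t^2-r^2/3)=-\tfrac12\big(\kappa t^2+\kappa^{-1/3}r^2\big)+O(\epsilon^2).
\]
This is the edge profile with $n'=\kappa^{-2/3}n$. The term $\bar\epsilon(h_0+h_1t)$ changes $a$, and it changes $p$ and hence $\sigma_p$ by $O(\epsilon/s)$. So \eqref{close} holds. On $W_{\theta K}$ we have $|t|,r\le C\theta^{1/3}$, so the new flatness is at most $C\epsilon\,\theta^{-2/3}(\theta+\eta_0+\epsilon+1/s)$.

In the bulk, we absorb the first-order Taylor polynomial of $h$ into $(a,p,n)$. The new flatness is at most $C\epsilon\,\theta^{-1}(\theta^2+\eta_0+\epsilon+1/s)$. Both bounds are below $\epsilon/2$ if we choose $\theta$, then $\eta_0$, then $\epsilon_0$ small. \qed

\section{The comparison principle}\label{S6}

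Here we prove Proposition \ref{dominate} and Theorem \ref{comparison}, using only Section \ref{S3}.

\subsection{Surgery}

Fix a block, a fence and a small constant $w\le1/(4A)$, and let $s$ be large. A \emph{run} is a maximal horizontal segment of $\{X>\varphi\}$. It is \emph{tall} if $X-\varphi>w$ somewhere on it. Given a cap, let $S$ be the union of its tall runs, and put $\bar u=(X-\varphi)\mathbf 1_S$. Since a cap is a union of components,
\begin{equation}\label{neighbor}
(i,t)\in S,\ (i\pm1,t)\notin S\quad\Longrightarrow\quad X_{i\pm1}(t)\le\varphi_{i\pm1}(t)+w .
\end{equation}
We write $\hat\varphi$ for the fence in lattice units, and $\hat u=L-\hat\varphi$. For a run $\{i\}\times\ii{a,b}$ put $n=\max(1,\lfloor\min(b-a,s^2)/3\rfloor)$. Call the run \emph{short} if $b-a<s^2$. We use Lemma \ref{walk} with $\omega=w\sigma_p/3$, and take $n_*\ge\max(4,2C_0)$.

\emph{Fillings.} If $n\ge n_*$, a \emph{filling} of the run is a path from $\lfloor\hat\varphi_i(a)\rfloor$ to $\lfloor\hat\varphi_i(b)\rfloor$ that stays in the \emph{tube} $\varphi_i-w\le X_i\le\varphi_i$ and has $\hat u\le-1$ on $\ii{a+C_0,b-C_0}$. If $n<n_*$, the only filling is $\lfloor\hat\varphi_i\rfloor$.

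Replacing all runs of $S$ by fillings preserves the order. Indeed, different tubes are disjoint. An unchanged curve above a replaced one stays above it, because curves are only lowered. An unchanged curve below stays below by \eqref{neighbor}, and so does the floor, by the definition of a cap.

\emph{Markers.} If $n\ge n_*$, let $l$ be the largest power of two not exceeding $n/2$. The \emph{left marker} of the run records $i$, $l$ and the first multiple of $l$ that is at least $a+C_0$. The right marker is defined symmetrically. If $n<n_*$, the markers record $i$, $l=1$ and the endpoints.

After a replacement, the markers determine each endpoint up to $C_0+1$ choices. Indeed, the last time up to the left marker at which $\hat u>-1$ lies in $\ii{a,a+C_0}$. Recording markers in place of endpoints is what keeps our errors free of factors $\log s$.

\emph{Weights.} On each row let $\zeta_t=\zeta(\hat\varphi(t+1)-\hat\varphi(t))$. By summation by parts, the $\mu$-weight of a path on a run is a path-independent factor times
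\[
\pr^\varphi(\text{path})\exp\Big(\sum_{t=a}^b(\zeta_t-\zeta_{t-1})\hat u(t)+\zeta_{a-1}\hat u(a)-\zeta_b\hat u(b)\Big).
\]
Let $\Xi$ be the sum of $(\zeta_t-\zeta_{t-1})\hat u(t)$ over $S$. Since $\zeta'(p)=\sigma_p^{-2}$, in cell coordinates we have
\begin{equation}\label{Xi}
\Xi=\sum_i\int F_i\,(X_i-\varphi_i)\mathbf 1_S,\qquad|F_i|\le C/K .
\end{equation}
For the fence of a barrier, $KF_i(t)=\Phi_{tt}(t/K,y_i)+O(1/s)$.

Let $E$ be an event, with a cap chosen for each of its configurations. For each resulting $S$ define
\[
Z_{\rm old}(S)=\sum e^\Xi\prod_{\rm runs}e^{-c_\mu(\hat u(a)+\hat u(b))/2}\,\pr^\varphi(\text{path}),\qquad Z_{\rm new}(S)=\sum e^\Xi\prod_{\rm runs}\pr^\varphi(\text{path}).
\]
The first sum is over the distinct restrictions to $S$ of configurations in $E$ that produce $S$. The second is over fillings. For a run, put $\varrho=\min(s^2/n,s)$.

\begin{lemma}\label{surgery}
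Suppose that all markers lie in a deterministic set of $\mathfrak a$ cells, and that $Z_{\rm old}(S)/Z_{\rm new}(S)\le D\prod_{\rm runs}Ce^{-c\varrho}$ for every $S$. Then $\pr(E)\le De^{C'\mathfrak a}$.
\end{lemma}

\begin{proof}
A replacement shortens the step entering a run, so that it lands at $\lfloor\hat\varphi(a)\rfloor$. The new step is at least $\lceil p_0\rceil-1$, so it lies in the support of $\mu$. By \eqref{tail}, the weight of the old step is at most $Ce^{-c_\mu\hat u(a)}$ times that of the new one. The exit step is symmetric.

Since $|\zeta|\le c_\mu/4$, the configurations of $E$ that produce $S$ have total weight at most $C^{\#\rm runs}Z_{\rm old}/Z_{\rm new}$ times that of all their replacements. For a given set of markers, any configuration is a replacement for at most $C^{\#\rm runs}$ sets $S$. So $\pr(E)$ is at most $D$ times a sum over sets of markers, in which a marker of scale $l$ has weight $C\exp(-c\min(s^2/l,s))$. A cell contains at most $Cs^2/l$ possible markers of scale $l$. Their total weight, summed over powers of two $l\le s^2$, is bounded. The sum over sets is therefore at most $e^{C'\mathfrak a}$.
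\end{proof}

We estimate the partition functions by cutting $S$ into non-overlapping rectangles of rows and times. By the Markov property, we may integrate these out in decreasing order of starting time. Each is then bounded by its supremum, or infimum, over the permitted starting points.

\subsection{An energy bound}\label{S62}

The \emph{energy} of a cap is
\[
\mathcal E(u)=\sum_{\rm cells}\min\big((\osc u)^2,\ s\osc u\big).
\]
By Cauchy--Schwarz, a row on which $u$ changes by $h$ within $j$ cells contributes at least
\begin{equation}\label{rowenergy}
c\min(h^2/j,\ sh).
\end{equation}

\begin{lemma}\label{energy}
For any fence of size $K\ge1$, large $s$ and $x\ge0$, the probability that some cap has $\mathcal E(u)\ge CK^2+x$ is at most $e^{-cx}$.
\end{lemma}

\begin{proof}
Since $|u-\bar u|\le w$, it suffices to bound the probability of $\mathcal E(\bar u)\ge x$ by $e^{CK^2-cx}$. Cut each run into two \emph{end pieces} of $n$ steps and middle pieces of between $n$ and $3n$ steps. A run with $n<n_*$ is a single piece. The number of pieces is at most $CK^2+3\,\#\text{runs}$.

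Use Lemma \ref{walk}(iii) on the first piece and, reversed, on the last. Use (iv) on the middle pieces, summing over the endpoints of all but the last of them. This gives
\[
Z_{\rm new}\ge e^{-CK^2}\prod_{\rm runs}cn^{-3/2}.
\]

For the old paths, put $\Sigma=\sum_{\rm pieces}\Gamma+\frac{c_\mu}4\sum_{\rm runs}(\hat u(a)+\hat u(b))$. We note three facts.
\begin{itemize}
\item $\mathcal E(\bar u)\le C\Sigma$, because a cell meets boundedly many pieces of any one run.
\item A short run contributes at least $c\varrho$ to $\Sigma$, because it is tall. The other runs have $\varrho\le C$.
\item By \eqref{Xi}, $\Xi\le C\sum_i\max\bar u_i\le C\sum_{\rm cells}\osc\bar u\le\Sigma/3+CK^2$ for large $s$.
\end{itemize}
So on our event, $e^\Xi\le e^{CK^2-cx}e^\Sigma\prod Ce^{-c\varrho}$. Apply Lemma \ref{walk}(ii) to the end pieces and (i) to the others, and sum over $\hat u(a)$ and $\hat u(b)$. We obtain
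\[
Z_{\rm old}\le e^{CK^2-cx}\prod_{\rm runs}Cn^{-3/2}e^{-c\varrho}.
\]
The powers of $n$ cancel, and Lemma \ref{surgery} applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{dominate}]
Reflect, so that there is no floor. Take a fence that exceeds $B$ at the first and last times, with $\varphi_i=-B-1-i$ on $[-R-3,R+3]$. Its constants $A,K$ depend only on $k,R,B$. On $\{\max|X|\le B\}$, the whole set $\{X>\varphi\}$ is a cap, and each row has a tall run covering $[-R-3,R+3]$.

Repeat the last proof with $x=0$, choosing the pieces so that $[-R-1,R]$ is a union of middle pieces on every row. On this rectangle the walks have step law $\mu_p$. Keep the indicator of $E$ there, and use Cauchy--Schwarz with Lemma \ref{walk}(i). This gives the extra factor $\sup_x\mathbf P_x(E)^{1/2}$ in $Z_{\rm old}$.
\end{proof}

The next lemma shows that a few curves cannot escape from the rest.

\begin{lemma}\label{outlier}
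Let $K,s$ be large. Consider a block on an interval of length at most $AK$, an index $j<K$, and an affine function $\ell$ with $|\ell'|\le A$. Outside an event of probability $Ce^{-c\sqrt K}$, the following holds for every time interval $I$. If $X_{j+1}\le\ell$ on $I$ and $X_1\le\ell$ at the ends of $I$, then
\[
X_1\le\ell+C\sqrt{jK}+CK^{3/4}\log K\quad\text{on }I.
\]
\end{lemma}

\begin{proof}
Condition on $X_{j+1}$. Pass to cell coordinates with $s'=s\sqrt{K/j}$ in which $\ell=0$. The constants $\varphi_i=j+1-i$ form a fence of size $j$ for the top $j$ curves. The part of $\{X>\varphi\}$ over $I$ is a cap. By Lemma \ref{energy}, its energy is at most $Cj^2+j\sqrt K$, outside an event of probability $e^{-c\sqrt K}$.

If curve $\lceil j/2\rceil$ reaches height $j+h$, then by \eqref{rowenergy} the energy is at least $c\min(h^2,s'hj)$. Hence $h\le C(j+\sqrt jK^{1/4})$. In the original cell coordinates this says
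\[
X_{\lceil j/2\rceil}\le\ell+C\sqrt{jK}+CK^{3/4}\quad\text{on }I.
\]
Raise $\ell$ by this amount, replace $j$ by $\lceil j/2\rceil-1$, and repeat until $j=0$.
\end{proof}

\subsection{Proof of Theorem \ref{comparison}}

Put $m=\delta^{-100}$ and $\tau=m^{1/4}$, and assume $K,s\ge m^{100}$. Let $g_i=\varphi_i-\varphi_{i+1}$ and $P_i(t)=P(t/K,i/K)$. The bounds on $P$ show that $P_ig_i\le C$, and that any $j$ consecutive $g_i$ have sum at most $CK^{1/3}j^{2/3}$. Since the curves are ordered, the excess of a cap satisfies
\begin{equation}\label{vertical}
u_{i+1}\le u_i+g_i .
\end{equation}
By Lemma \ref{energy}, at a cost of $e^{-cK^2}$ we may assume that every cap has $\mathcal E(u)\le CK^2$. In Steps 1--3 we show that, outside an event of probability $\exp(-\delta^{11}K^2)$, every strict cap allowed in (a) or (b) satisfies
\begin{equation}\label{volume}
\sum_i\int(u_i-\delta K)_+<\tfrac12\delta^9K^3 .
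\end{equation}

\step1 We choose a level at which the cap has a small boundary. Divide the domain into \emph{boxes} $\ii{jm,(j+1)m}\times[l\tau,(l+1)\tau]$. Rows divisible by $m$ are \emph{walls}, and the others are \emph{inner} rows. The \emph{enlargement} of a box extends it by two time units on each side.

For $z\in w\mathbb N$ with $z\le K/m$, the set $\{u>z\}$ is a cap for the fence $\varphi+z$. Let $S_z$ be the union of its tall runs. A box is \emph{full} if its enlargement lies in $S_z$ and $P\ge1/m$ on it. It is \emph{empty} if it misses $S_z$, and \emph{mixed} otherwise.

Boxes on which $P<1/m$ somewhere, or whose enlargement leaves the domain, cover at most $CK^2/m$ cells. The enlargement of any other mixed box contains a point with $u>z$ and a point with $u\le z+w$. Put $\tilde u=\min(u,K/m+1)$. A given box has this property for at most $2+\osc(\tilde u)/w$ levels, where the oscillation is over its enlargement.

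By \eqref{vertical}, the total variation of $\tilde u$ in $i$ at a fixed time is at most $CK$. The energy bound gives $\sum_{\rm cells}\osc\tilde u\le CK^2$. So the oscillations over all enlarged boxes sum to at most $CK^2$. Averaging over $z$, we find a level with at most $CKm$ such boxes. At this level the mixed boxes cover at most $CK^2/m$ cells.

Fix the level and the types of all boxes. There are at most $e^{CK^2/m}$ choices. Let $E$ be the event that \eqref{volume} fails for a cap with these data. In Steps 2 and 3 we rename $\varphi+z$ as $\varphi$ and $S_z$ as $S$. Then $\sum_i\int\bar u_i\ge\delta^9K^3/2$ on $E$. All markers, end pieces and short runs lie in mixed boxes.

For a full box $B$, let $P_B$ be the minimum of $P$ on it, and define $g_B$ by $P_B=\pi^2/(3g_B^3)$. On $B$, the function $|\Phi_y|$ is at most $Cm^{1/3}$ and is $Cm^{4/3}$-Lipschitz. So Lemma \ref{box} applies with $g=g_B$. Put
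\[
\mathcal F=\sum_{B\text{ full}}\frac{\pi^2m\tau}{6g_B^2}.
\]

\step2 We bound $Z_{\rm old}$. We have $K(P_i-P_{i-1})=P_y+O(K^{-1/2})$. Since the cap is strict, $F_i\le-(P_i-P_{i-1})-\delta/(2K)$ on $S$. Sum by parts in $i$. The boundary terms $P_0\bar u_1$ and $P_K\bar u_K$ vanish by hypothesis, so
\[
\Xi\le-\tfrac14\delta^{10}K^2+\sum_{i=1}^{K-1}\int P_i\,(g_i-G_i),\qquad G_i=g_i+\bar u_i-\bar u_{i+1}.
\]
By \eqref{neighbor}, $G_i\ge-w$. So each integrand is at most $C$, and it is nonpositive unless $(i+1,t)\in S$. The terms that involve a wall or a mixed box therefore contribute at most $CK^2/m$.

Between inner rows of a full box, $G_i=X_i-X_{i+1}\ge0$. The remaining terms of such a box contribute at most
\[
\frac{\pi^2m\tau}{3g_B^2}+1-P_B\int(X_{\rm top}-X_{\rm bottom}),
\]
where top and bottom refer to its inner rows. Apply Lemma \ref{box}(a) to each of the at most $CK^2/(m\tau)$ full boxes. Treat end pieces and short runs as in Lemma \ref{energy}, and bound all other stretches by one. Since $\frac13-\frac12=-\frac16$, we get
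\[
Z_{\rm old}\le\exp\big(-\tfrac14\delta^{10}K^2-\mathcal F+CK^2m^{-1/5}\big)\prod_{\rm runs}Cn^{-3/2}e^{-c\varrho}.
\]

\step3 We bound $Z_{\rm new}$, after changing the definition of a filling inside full boxes. All runs that are not short have the same value of $h$ in Lemma \ref{walk}. Let $d$ be the depth $3h/2$ expressed in cell units. In a full box, we require the inner rows to perform the event of Lemma \ref{box}(b), in place of staying in their tubes. They then stay between the tubes of the two walls, so the order is preserved. The end pieces are unchanged, so Lemma \ref{surgery} still holds.

By Lemma \ref{walk}(iv), entering a gate from a tube costs a factor $cm^{-2}$. This happens at most $m$ times per full box. Tubes cost a constant factor per piece, and they are used in at most $CK^2/m$ cells. Fillings satisfy $|X-\varphi|\le m^2$, so $|\Xi|\le CKm^2$. Hence
\[
Z_{\rm new}\ge\exp\big(-\mathcal F-CK^2m^{-1/5}\big)\prod_{\rm runs}cn^{-3/2}.
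\]
The free energy $\mathcal F$ cancels in the ratio, and $m^{-1/5}=\delta^{20}$. Lemma \ref{surgery} and a sum over the choices made in Step 1 prove \eqref{volume}.

\step4 We return to the original fence and pass to a uniform bound. Suppose $u_i(t)\ge4\delta K$ for some $i>\delta^2K$. By \eqref{vertical}, each of the $\delta^2K$ rows above row $i$ has excess at least $3\delta K$ at time $t$.

Suppose such a row falls below $2\delta K$ within time $\delta^6K$, as it must if the time interval ends first. By \eqref{rowenergy}, it then has energy at least $c\delta^{-4}K$. So at most $C\delta^4K$ rows do this. Each of the others contributes at least $\delta^7K^2$ to \eqref{volume}, which is a contradiction. Thus $u_i<4\delta K$ for all $i>\delta^2K$.

For $i\le\delta^2K$, \eqref{vertical} gives $u_i\le u_1+\delta K$. This proves (a), and it proves (b) for caps that avoid row $1$.

It remains to bound $u_1$ when $\Phi(\cdot,0)$ is concave. Let $j=\delta^2K$, and let $I$ be a run of the cap on row $1$, extended by one step on each side. If $X_{j+1}(t)>\varphi_1(t)$ at some $t\in I$, then the points $(1,t),\dots,(j+1,t)$ all belong to the cap. So $X_{j+1}\le\varphi_1+4\delta K$ on $I$.

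Take the tangent lines to $K\Phi(\cdot/K,0)$ at times spaced $\delta K$ apart, and raise them by $4\delta K$. By concavity, each of these $O(1/\delta)$ lines satisfies the hypothesis of Lemma \ref{outlier} on $I$. At every time, one of them is within $C\delta K$ of $\varphi_1$. Hence $u_1\le C\delta K$ outside an event of probability $C\delta^{-1}e^{-c\sqrt K}$. This proves (b). \qed

\end{document}
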